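# Brownian motion of the Abraham charge in thermal radiation at arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a rigid charge with relativistic kinetic energy, coupled to the three-dimensional Maxwell field in thermal equilibrium. We prove that its position converges under diffusive scaling to a non-degenerate Brownian motion. This holds at every temperature and for every non-zero smooth, radial, compactly supported charge distribution. The main obstacle is that the charge can travel arbitrarily close to the speed of light, so that the memory of the field is unbounded. We control this regime by showing that a fast charge correlates the waves that it scatters, which cannot go on for long in equilibrium.

## 1. Introduction

A long-standing aim of statistical mechanics is to prove that a particle in a fixed Hamiltonian system performs a Brownian motion on large scales. This has been achieved for certain static periodic media [BS81, K87] and for one-dimensional gases with equal masses [H65]. For a dynamical medium in higher dimensions, the known results typically require a second limit, in which the mass ratio, the density or the interaction degenerates [DGL81, BGS16, BL26].

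For media made of waves, De Roeck and Fröhlich [DF11] and De Roeck and Kupiainen [DK13] proved diffusion for a heavy quantum lattice particle with an internal degree of freedom, at small fixed coupling. Their methods require the field correlations to be integrable in time. This excludes photons in three dimensions, and both this case and the removal of the large mass are singled out as challenges in [DK13, Section 1].

This paper treats the classical problem of a charge in three-dimensional thermal radiation, whose study goes back to Einstein and Hopf [EH10]. We use the standard model of an extended charge, the Abraham model [S04]. In units where the speed of light and the bare mass equal one, it reads

$$
\begin{aligned}
&\partial_tB=-\nabla\times E,\qquad \partial_tE=\nabla\times B-\rho(x-q)v,\qquad \nabla\cdot B=0,\qquad \nabla\cdot E=\rho(x-q),\\
&\dot q=v=p/\gamma,\qquad \gamma=\sqrt{1+|p|^2},\qquad \dot p=(\rho*E)(q)+v\times(\rho*B)(q).
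\end{aligned}\tag{1.1}
$$

In *equilibrium* at inverse temperature $\beta$, we take $q(0)=0$ and give $p(0)$ the density proportional to $e^{-\beta\gamma}$. The transverse part of $E(0)$ and the field $B(0)$ are divergence-free white noises of variance $\beta^{-1}$, independent of each other and of $p(0)$. The initial data are the only source of randomness.

For finite-energy fields, the long-time behavior of (1.1) has been studied in detail. Under a non-resonance condition on $\rho$, the charge settles into uniform motion [KS00, S04]. At positive temperature, Jakšić and Pillet [JP98] proved return to equilibrium for confined particles coupled to a wave field in the dipole approximation, which breaks translation invariance. De Bièvre and Parris [DP11] gave heuristic and numerical evidence for diffusion in related translation-invariant models. We are not aware of a published theorem on the long-time behavior of (1.1) at positive temperature.

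**Theorem 1.1** (Diffusion in the Abraham model). *Let $\rho\in C_c^\infty(\mathbb R^3)$ be radial and not identically zero, and let $\beta>0$.*

1. *In equilibrium, $|\mathbb E[v(0)\cdot v(t)]|\le C_At^{-A}$ for all $A,t>0$, and*
$$D:=\frac13\int_0^\infty\mathbb E[v(0)\cdot v(t)]\,dt>0 .$$
2. *In equilibrium, $\varepsilon q(\cdot/\varepsilon^2)$ converges in law in $C([0,\infty);\mathbb R^3)$, as $\varepsilon\to0$, to $\sqrt{2D}$ times a standard Brownian motion.*
3. *If the field is thermal and $p(0)$ is deterministic, the same convergence holds for Lebesgue-almost every $p(0)$. For these $p(0)$, the law of $p(t)$ converges to the equilibrium law in total variation.*

**Remark 1.2.** We comment on the scope of the theorem.

1. There is no small parameter and no condition on the zeros of $\hat\rho$. Any other positive bare mass reduces to (1.1) by rescaling $\rho$ and $\beta$.
2. The thermal state is the classical one. We make no claim about the quantum problem of [DK13].
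3. The proof uses compactness and gives no explicit bounds on $D$.

We now describe the proof. We write the field as a superposition of plane waves, with one white noise profile for each direction $\omega\in S^2$. The charge only feels a bounded window of each profile, and this window advances at speed $1-\omega\cdot v$. The momentum and the part of the field that has already reached the charge therefore form a Markov process.

The difficulty is that $1-\omega\cdot v$ is not bounded below. A charge with energy $\gamma$ travels alongside its forward waves for a time of order $\gamma^2$. Its velocity also responds to forces only at order $1/\gamma$, so that friction becomes weak. To obtain a summable mixing rate, we must show that long fast episodes are very rare.

We do this without computing the friction. In equilibrium, both the incoming and the outgoing waves are exactly white. On the other hand, a fast charge scatters waves from one direction into another with a Doppler shift, and this creates a correlation of order $1/\gamma$ between the outgoing waves. The correlation can be detected in bounded time, using only directions away from the forward one. A long fast episode would thus be a large deviation of the outgoing field. We estimate its probability by time reversal, in the spirit of the forward–backward martingales of Lyons and Zheng [LZ88].

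It then remains to couple two solutions with bounded data. As in [AKSS07], we do this by proving that a linearized control problem is surjective. The obstruction is a perturbation that never radiates, and we show that a suitable incoming wave removes it. As in [H05], the explicit invariant measure then takes the place of global controllability.

The paper is organized as follows. In Section 2, we construct the Markov process, state three main propositions, and deduce Theorem 1.1 from them. The propositions are proved in Sections 3, 4 and 5. The appendices establish the invariance of the Gibbs measure and the Markov property.

## 2. Setup and main propositions

Implicit constants may depend on $\rho$, $\beta$ and the exponent $A$ of an $L^A$-norm. Events indexed by $N$ hold *with overwhelming probability* (w.o.p.) if their complements have probability $O_A(N^{-A})$ for every $A$. The total variation distance $d_{TV}$ takes values in $[0,1]$. We write $\Pi_\omega=1-\omega\otimes\omega$ and $\Lambda(v)(E,B)=E+v\times B$.

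For $z=(t,x)$, let $u_\omega(z)=t-\omega\cdot x$. Let $\mathcal C=\{|x|\le t\}$ and $\mathcal C_T=\mathcal C\cap\{t\le T\}$. We write $z\le z'$ if $z'-z\in\mathcal C$, and $z\prec z'$ if $z'-z$ lies in the interior of $\mathcal C$. The formula for the area of a spherical cap gives

$$
|\{\omega\in S^2:u_\omega(z)\le b\}|\le 4\pi b/t\qquad\text{for }z=(t,x)\in\mathcal C,\ b>0.\tag{2.1}
$$

### 2.1. Plane wave coordinates

Let $\mathfrak h$ be the space of $h\in L^2(S^2\times\mathbb R;\mathbb R^3)$ with $\omega\cdot h(\omega,s)=0$. By Plancherel's theorem in polar coordinates,

$$
(E,B)(z)=(8\pi^2)^{-1/2}\int_{S^2}(\partial_sh,\ \omega\times\partial_sh)(\omega,u_\omega(z))\,d\omega
$$

defines an isometry from $\mathfrak h$ onto the $L^2$-solutions of the vacuum Maxwell equations. This is the translation representation of Lax and Phillips [LP67].

Set $\sigma(y)=(8\pi^2)^{-1/2}\int_{\mathbb R^2}\rho(y,x')\,dx'$ and $\kappa=\sigma'$. Then $\sigma$ is even and non-zero, and we let $[-R,R]$ be the convex hull of $\operatorname{supp}\kappa$. Convolving the above solution with $\rho$ gives

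$$
\mathsf F[h](z)=(\mathsf E[h],\mathsf B[h])(z)=\iint\kappa(u_\omega(z)-s)\,(h,\omega\times h)(\omega,s)\,ds\,d\omega .
$$

This is a smooth function of $z$ for every distribution $h$.

The Coulomb field of the charge exerts no force on it. Let $z_t=(t,q(t))$, and let $a_t$ be the profile of the vacuum solution that agrees with the transverse field at time $t$. Testing Maxwell's equations against vacuum solutions turns (1.1) into

$$
\dot q=v,\qquad\dot p=\Lambda(v)\mathsf F[a_t](z_t),\qquad\partial_ta_t(\omega,s)=-\kappa(u_\omega(z_t)-s)\Pi_\omega v.\tag{2.2}
$$

In equilibrium, $a_0=W$ is a white noise on $\mathfrak h$ with covariance $\beta^{-1}$, which we realize as a random distribution.

More generally, for $F\in C^1(\mathcal C;\mathbb R^6)$ and $k\in\mathfrak h$, we consider

$$
\dot q=v,\qquad\dot p=\Lambda(v)(F+\mathsf F[b_t])(z_t),\qquad\partial_tb_t=-\kappa(u_\omega(z_t)-s)\Pi_\omega v,\tag{2.3}
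$$

with initial data $(0,p(0),k)$. This is an ODE in $\mathbb R^6\times\mathfrak h$. It is globally well-posed, because $z_t\in\mathcal C$ and $\|b_t\|\le\|k\|+Ct$. We call $r_t=b_t-k$ the *emitted profile*. Equation (2.2) is the case $F=\mathsf F[W]$, $k=0$, with $a_t=W+r_t$.

The incoming and outgoing regions at $z$ are

$$
I(z)=\{s>u_\omega(z)+R\},\qquad O(z)=\{s<u_\omega(z)-R\}.
$$

A profile supported in $I(z)$ produces no field at points $z'\le z$, and one supported in $O(z)$ produces none at points $z'\ge z$. The emitted profile $r_t$ vanishes on $I(z_t)$.

Define $(\theta_za)(\omega,s)=a(\omega,s+u_\omega(z))$ and $a^\sharp(\omega,s)=-a(-\omega,-s)$. Then $\psi_t=\theta_{z_t}a_t$ is the field seen from the charge. The next lemma is proved in Appendix A.

**Lemma 2.1** (Invariance and reversibility). *In equilibrium, $(p(t),\psi_t)$ is stationary. For every $S>0$, the processes $(p(t),\psi_t)_{t\in[0,S]}$ and $(-p(S-t),\psi_{S-t}^\sharp)_{t\in[0,S]}$ have the same law.*

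### 2.2. The Markov process

Let $\chi$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. The field of the part of $a$ that has arrived at $z$ is

$$
\mathsf F^z[a](z')=\lim_{j\to\infty}\mathsf F\big[\chi(2^j(s-u_\omega(z)-R))\,a\big](z').
$$

We call $a$ *regular* if the limit exists locally uniformly in $(z,z')$, together with all $z'$-derivatives. The regular distributions form a $\theta$-invariant linear space containing $\mathfrak h$, and $W$ is a.s. regular (Appendix B). For $0\le z\le z'$, set

$$
J[a](z,z')=(\mathsf F^z[a]-\mathsf F^0[a])(z'),\qquad G[a](z')=J[a](z',z')=(\mathsf F[a]-\mathsf F^0[a])(z').
$$

**Definition 2.2** (State). Let $\mathcal X$ be the space of pairs $\mathbf x=(p,Z)$, where $p\in\mathbb R^3$ and $Z\in C^8(\mathcal C;\mathbb R^6)$ vanishes for $t-|x|\ge2R$. We give it the topology of local $C^8$-convergence. The state at time $t$ is
$$X_t=(p(t),Z_t),\qquad Z_t=\mathsf F^0[\psi_t]\big|_{\mathcal C}.$$
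We call $Z_t$ the *memory field*, and we denote the equilibrium law of $X_0$ by $\mu$. We also write
$$\|Z\|=\sup_{z\in\mathcal C,\ |\alpha|\le9}|\partial^\alpha Z(z)|\in[0,\infty].$$

To start the dynamics from an arbitrary $\mathbf x=(p,Z)$, we solve (2.3) with $F=Z+G[W]$ and $k=0$, and set

$$
Z_t=\big(Z+J[W](z_t,\cdot)+\mathsf F[r_t]\big)(z_t+\cdot).\tag{2.4}
$$

For $\mathbf x=X_0$, this agrees with Definition 2.2.

For $z\ge0$, let $\mathcal F_z$ be generated by $p(0)$ and by $W$ outside $I(z)$. For $n\in\mathbb N$, let $\mathcal F_n$ consist of the events whose intersection with $\{z_n\prec z\}$ lies in $\mathcal F_z$ for all $z$. The following lemma is proved in Appendix B.

**Lemma 2.3** (Markov property). *The following hold in equilibrium and for every deterministic initial state.*

1. *The trajectory up to time $n$ and the fields $\mathsf F^{z_m}[W]$, $m\le n$, are $\mathcal F_n$-measurable. So is $\langle W,\varphi\rangle$ for every $\mathcal F_n$-measurable test function $\varphi$ vanishing on $I(z_n)$.*
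2. *The pair $\big((\theta_{z_n}W)|_{I(0)},\,J[\theta_{z_n}W]\big)$ is independent of $\mathcal F_n$, and its law does not depend on $n$.*

It follows that $(X_n)$ is a Markov chain with invariant measure $\mu$. We denote its kernel by $P$, and the law of $(q(T),X_T)$ started from $\mathbf x$ by $Q^T(\mathbf x,\cdot)$.

We will use the following bound several times. If $\xi_n$ is $\mathcal F_n$-measurable, $A\ge2$ and $1\le L\le2N$, then

$$
\Big\|\sum_{n<N}\big(\xi_n-\mathbb E[\xi_n\mid\mathcal F_{(n-L)_+}]\big)\Big\|_{L^A}\lesssim\sqrt{LN}\,\sup_n\|\xi_n\|_{L^A}.\tag{2.5}
$$

To see this, apply Burkholder's inequality to each residue class modulo $L$.

### 2.3. Main results

The first two propositions say that the equilibrium process spends most of its time in a compact set.

**Proposition 2.4** (Memory field). *There is $C$ such that, in equilibrium, $\sum_{n<N}\|Z_n\|^2\le CN$ w.o.p. Moreover, $\|Z_0\|<\infty$ a.s.*

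**Proposition 2.5** (Fast episodes). *For every $\varepsilon>0$ there is $\Gamma$ such that, in equilibrium, $\#\{n<N:|p(n)|>\Gamma\}\le\varepsilon N$ w.o.p.*

The third says that nearby states can be made to coalesce. Here $|\nu|$ denotes the total mass of a positive measure $\nu$.

**Proposition 2.6** (Local coupling). *Let $\mathbf x=(p,Z)\in\mathcal X$ with $Z$ bounded. There are $T\in\mathbb N$ and a non-zero positive measure $\nu$ on $\mathbb R^3\times\mathcal X$ such that $|(\nu-Q^T(\mathbf x',\cdot))_+|\to0$ as $\mathbf x'\to\mathbf x$.*

Let $\mathcal S$ be the set of $(p,Z)\in\operatorname{supp}\mu$ with $Z$ bounded, so that $\mu(\mathcal S)=1$. The support of a centered Gaussian measure is a linear space, so $\mathcal S$ is connected. Together with the Lindelöf property, this gives the following principle.

> **(C)** A measurable function that is $\mu$-a.e. constant near each point of $\mathcal S$ is $\mu$-a.e. constant. The same holds for $\mu\otimes\mu$ and $\mathcal S^2$.

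We now combine the three propositions into a mixing estimate.

**Proposition 2.7** (Mixing). *For every $A$, we have $\int d_{TV}(P^n(\mathbf x,\cdot),\mu)\,\mu(d\mathbf x)=O_A(n^{-A})$.*

*Proof.* Let $\mathbf P=P\otimes P$. The conclusion of Proposition 2.6 passes to $\mathcal X$-marginals, to later times and to products. Hence, for each $\mathbf y\in\mathcal S^2$ there are $T$ and $\nu_{\mathbf y}\neq0$ with

$$
|(\nu_{\mathbf y}-\mathbf P^T(\mathbf y',\cdot))_+|\to0\qquad\text{as }\mathbf y'\to\mathbf y.\tag{2.6}
$$

*Step 1: $\mu\otimes\mu$ is ergodic for $\mathbf P$.* Let $\varphi$ be the indicator of an invariant set. For a.e. $\mathbf y'$, the measure $\mathbf P^T(\mathbf y',\cdot)$ is concentrated on $\{\varphi=\varphi(\mathbf y')\}$. If $\mathbf y'$ is close to $\mathbf y$, then by (2.6) this set carries more than half of the mass of $\nu_{\mathbf y}$. This determines $\varphi(\mathbf y')$, so (C) applies.

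*Step 2: Uniform overlap.* We claim that for each compact $K\subset\mathcal S$ there are $n_0$ and $\varepsilon>0$ with

$$
d_{TV}(P^{n_0}(\mathbf x,\cdot),P^{n_0}(\mathbf x',\cdot))\le1-\varepsilon\qquad\text{for }\mathbf x,\mathbf x'\in K.\tag{2.7}
$$

By Proposition 2.6, such a bound holds on some open set $V$ with $\mu(V)>0$. Let $\mathcal A$ be the set of pairs from which the product chain reaches $V^2$ with positive probability. By Step 1, $\mathcal A$ has full measure.

Every $\mathbf y\in\mathcal S^2$ is therefore a limit of points $\mathbf y'$ with $\mathbf P^T(\mathbf y',\mathcal A)=1$. By (2.6), $\nu_{\mathbf y}$ is concentrated on $\mathcal A$, so $\nu_{\mathbf y}\mathbf P^n(V^2)>0$ for some $n$. By (2.6) again, $\mathbf P^{T+n}(\cdot,V^2)$ is bounded below near $\mathbf y$. Thus a bound of the form (2.7) holds near $\mathbf y$. The claim follows, since $K^2$ is compact and the distance in (2.7) is non-increasing in $n_0$.

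*Step 3: Coupling.* Let $K$ be the intersection of $\operatorname{supp}\mu$ with the closure of $\{|p|\le\Gamma,\ \|Z\|\le\Gamma\}$. By Arzelà–Ascoli, $K$ is a compact subset of $\mathcal S$. For $\Gamma$ large, Propositions 2.4 and 2.5 show that w.o.p. $X_n\notin K$ for at most $N/4$ times $n<N$.

Start two copies of the chain from $\mu\otimes\mu$. Whenever both are in $K$, run the next $n_0$ steps with a maximal coupling of the endpoints. Otherwise, take independent steps. Once the copies agree, keep them equal.

Each copy is a stationary $P$-chain, so w.o.p. both are in $K$ at $N/2$ or more times before $N$. On that event, if they have not merged by time $N+n_0$, then at least $N/(2n_0)$ attempts have failed. By (2.7), this has probability at most $(1-\varepsilon)^{N/(2n_0)}$. ∎

*Proof of Theorem 1.1.* Since $|v|\le1$ and $\mathbb Ev=0$, Proposition 2.7 gives the decay of the velocity correlation. It follows that $\mathbb E|q(t)|^2/t\to6D$.

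We use the martingale approximation of Gordin and Lifšic [GL78]. Let $\varphi(\mathbf x)=\mathbb E_{\mathbf x}q(1)$. By Proposition 2.7, the series $\Phi=\sum_{n\ge0}P^n\varphi$ converges in $L^2(\mu)$. Then

$$
M_n=q(n)+\Phi(X_n)-\Phi(X_0)
$$

is a martingale with stationary, square-integrable increments. By rotation invariance, their covariance is $2D$ times the identity.

The conditional covariance of an increment is a function of the ergodic chain $(X_n)$, and Lindeberg's condition follows from stationarity. The martingale invariance principle [HH80] therefore applies to $M$. Stationarity also gives $\max_{n\le N}|\Phi(X_n)|=o(\sqrt N)$ in probability. This proves part 2.

Suppose that $D=0$. Then $M=0$, so for $\mu$-a.e. $\mathbf x'$ and every $T$, the measure $Q^T(\mathbf x',\cdot)$ is concentrated on
$$\{(q,\mathbf x''):q+\Phi(\mathbf x'')=\Phi(\mathbf x')\}.$$
As in Step 1 above, Proposition 2.6 and (C) show that $\Phi$ is a.e. constant. Hence $q(1)=0$ a.s. This is false, because $p(0)$ is independent of $W$ and can be much larger than the force on $[0,1]$. Thus $D>0$, which completes part 1.

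Finally, the distance between $\mu$ and the law of $X_n$ given $p(0)$ is non-increasing in $n$. By Proposition 2.7, it tends to zero for a.e. $p(0)$. A bounded initial time interval does not affect the scaling limit, so part 3 follows. ∎

## 3. The memory field

We first bound the field emitted by the charge. The bound is uniform in the speed, because a charge couples weakly to waves that travel with it.

**Lemma 3.1** (Self-field). *For every path with $|v|\le1$, every $t\ge0$ and every $z'\ge z_t$, we have $|\partial^\alpha\mathsf F[r_t](z')|\le C_\alpha$.*

*Proof.* By definition,

$$
|\partial^\alpha\mathsf F[r_t](z')|\lesssim\int_0^t\!\int_{S^2}\mathbf 1\{u_\omega(z'-z_\tau)\le2R\}\,|\Pi_\omega v(\tau)|\,d\omega\,d\tau.
$$

Let $t'$ be the time coordinate of $z'$. The times with $t'-\tau\le1$ contribute $O(1)$.

Now consider the times with $t'-\tau\in[L,2L]$, where $L\ge1$ is dyadic. The function $\tau\mapsto u_\omega(z'-z_\tau)$ is non-negative and has derivative $-(1-\omega\cdot v)$. By (2.1), applied at the last of these times, only a set of directions of area $O(1/L)$ contributes.

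For each such direction, the contributing times form an interval on which $\int(1-\omega\cdot v)\,d\tau\le2R$. Since $|\Pi_\omega v|^2\le2(1-\omega\cdot v)$, Cauchy–Schwarz bounds the time integral by $C\sqrt L$. Summing $L^{-1/2}$ over $L$ finishes the proof. ∎

Next, we show that noise which arrived long ago is weak, uniformly over all possible trajectories.

**Lemma 3.2** (Old noise). *For $L\ge1$, let $M(L)$ be the supremum of $|\partial_{z'}^\alpha\mathsf F^z[W](z')|$ over $|\alpha|\le9$ and over $0\le z\le z'$ with $t\le L$ and $t'-t\ge L-1$. Then $\|M(L)\|_{L^A}\lesssim L^{-1/3}$ for every $A$.*

*Proof.* Cover the admissible pairs with $1+t'-t\in[\ell,2\ell]$ by $O(\ell^8)$ unit cubes. On one cube, our Gaussian field is the pairing of $W$ with bounded test functions supported in

$$
\{u_\omega(z')-R\le s\le u_\omega(z)+R\}.
$$

By (2.1), all these test functions live on one set of directions of area $O(1/\ell)$. Hence the field has variance $O(1/\ell)$, and its increments over a distance $d$ have variance $O(d/\ell)$.

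By Kolmogorov's criterion, the supremum over one cube is $O(\ell^{-1/2})$ in $L^A$. The supremum over all the cubes is thus $O(\ell^{-1/2+8/A})$. We take $A\ge48$ and sum over $\ell=L,2L,4L,\dots$ ∎

*Proof of Proposition 2.4.* We have $\|Z_0\|\le M(1)<\infty$. For $n\ge0$, put $m_j=(n+1-2^j)_+$. On $z_n+\mathcal C$,

$$
Z_n(\cdot-z_n)=\mathsf F[r_n]+\mathsf F^0[W]+\sum_{j:\,2^j\le n}\big(\mathsf F^{z_{m_j}}[W]-\mathsf F^{z_{m_{j+1}}}[W]\big).
$$

The first term has bounded norm by Lemma 3.1, and the second has norm at most $M(n+1)$.

Let $S_{n,j}$ be the norm of the $j$-th summand, which is $\mathcal F_n$-measurable. After translation by $z_{m_{j+1}}$, this summand is $J[\theta_{z_{m_{j+1}}}W](z,z')$ with $t\le2^j$ and $t'-t\ge2^j-1$. Lemmas 2.3 and 3.2 therefore give

$$
\mathbb E[S_{n,j}^A\mid\mathcal F_{m_{j+1}}]\lesssim2^{-jA/3}.
$$

By (2.5), $\sum_{n<N}S_{n,j}^2\le C2^{-2j/3}N+\mathcal R_j$, where $\|\mathcal R_j\|_{L^A}\lesssim2^{-j/6}\sqrt N$. Since $(\sum_jS_{n,j})^2\lesssim\sum_j2^{j/12}S_{n,j}^2$, we obtain

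$$
\sum_{n<N}\|Z_n\|^2\le CN+C\sum_{n<N}M(n+1)^2+C\sum_j2^{j/12}|\mathcal R_j|.
$$

The last two terms are $O(\sqrt N)$ in every $L^A$, and Markov's inequality concludes the proof. ∎

## 4. Fast episodes

In this section, we prove Proposition 2.5. By rotation invariance and a finite covering of $S^2$, it suffices to count the large momenta in a fixed narrow cone around $e_3$.

We first choose two test profiles that detect the Doppler shift. For $T\in\mathbb N$, call a smooth compactly supported profile $f$ *traversed* if

$$
\operatorname{supp}f\subset\{R+2<s<(1-\omega_3)T-R-2\}.
$$

Let $\mathcal B$ be the closed unit ball around $Te_3$. For $x\in\mathcal B$, set $f_x(\omega,s)=f(\omega,s+\omega\cdot(x-Te_3))$. Then

$$
\operatorname{supp}f_x\subset I(0)\cap O((T,x'))\qquad\text{for all }x,x'\in\mathcal B,\tag{4.1}
$$

and $f^{\rm out}=\theta_{(T,x)}f_x$ does not depend on $x$. For $|v|\le1$ with $Tv\in\mathcal B$, define

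$$
F_f(t)=\Lambda(v)\mathsf F[f_{Tv}](t,tv),\qquad\tilde F_f(t)=\Lambda(v)(\partial_t\mathsf F[f_{Tv}])(t,tv).
$$

For two traversed profiles $f$ and $g$, define

$$
\Theta(v)=\int_0^T\!\!\int_0^t(t-\tau)\Big[\tilde F_f(t)\cdot(1-v\otimes v)F_g(\tau)+\tilde F_g(t)\cdot(1-v\otimes v)F_f(\tau)\Big]d\tau\,dt.
$$

**Lemma 4.1** (Doppler correlation). *There are $T$ and traversed profiles $f,g$, supported on disjoint sets of directions, such that $\Theta(e_3)>0$.*

*Proof.* We first compute with plane waves $f=\delta_{-e_3}(\omega)\varphi_f(s)e_2$ and $g=\delta_{e_1}(\omega)\varphi_g(s)e_2$. At $v=e_3$, their Doppler factors $1-\omega\cdot v$ are $\lambda_f=2$ and $\lambda_g=1$.

Put $b_f(t)=(\sigma*\varphi_f)(\lambda_ft)$. Then $F_f=b_f'e_2$ and $\tilde F_f=\lambda_f^{-1}b_f''e_2$, and likewise for $g$. The functions $b_f$ and $b_g$ are supported in $(0,T)$, so integration by parts gives

$$
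\Theta(e_3)=(\lambda_g^{-1}-\lambda_f^{-1})\int b_f'\,b_g\,dt.
$$

Take any non-zero smooth $\varphi_f$ supported in $[T-1,T+1]$, and let $\varphi_g=\sigma*b_f'$. The support conditions hold for large $T$, and $\Theta(e_3)=\frac12\|\sigma*b_f'\|_{L^2}^2>0$.

Finally, replace the point masses by smooth densities on small caps, and $e_2$ by $\Pi_\omega e_2$. Positivity persists by continuity. ∎

We fix these $T,f,g$, and choose $\delta\le1/(2T)$ such that $\Theta(v)$ is bounded below by a positive constant for $|v-e_3|\le\delta$.

For large $\Gamma$, let $0\le w(p)\le|p|$ be a smooth function with the following properties:

- It is supported in $\{|p|\ge\Gamma,\ |p/|p|-e_3|\le\delta/2\}$.
- It equals $|p|$ on $\mathcal K=\{|p|\ge2\Gamma,\ |p/|p|-e_3|\le\delta/4\}$.
- It satisfies $|\nabla^jw(p)|\lesssim|p|^{1-j}$ for $j\le2$.

No constant in this section depends on $\Gamma$. Let $\mathcal G_n$ be the event that

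$$
|p(t)-p(t')|\le\tfrac{\delta}{100}|p(t)|\qquad\text{for all }t,t'\in[n,n+T].
$$

Our two observables are

$$
\begin{aligned}
Y_n^{\rm out}&=w(p(n+T))\,\langle\psi_{n+T},f^{\rm out}\rangle\,\langle\psi_{n+T},g^{\rm out}\rangle\,\mathbf 1_{\mathcal G_n},\\
Y_n^{\rm in}&=w(-p(n))\,\langle\psi_n,(f^{\rm out})^\sharp\rangle\,\langle\psi_n,(g^{\rm out})^\sharp\rangle\,\mathbf 1_{\mathcal G_n}.
\end{aligned}
$$

By Lemma 2.1, both are bounded in every $L^A$, and

$$
\sum_{n<N}Y_n^{\rm out}\quad\text{and}\quad\sum_{n<N}Y_n^{\rm in}\quad\text{have the same law.}\tag{4.2}
$$

Both are also $\mathcal F_{n+T}$-measurable. For $Y_n^{\rm out}$, this is immediate from Lemma 2.3. If $w(-p(n))\mathbf 1_{\mathcal G_n}\ne0$, then $|q(n+T)-q(n)+Te_3|\le1$. The test functions in $Y_n^{\rm in}$ are supported in $\{R+2<s<(1+\omega_3)T-R-2\}$, so they are then no longer incoming at time $n+T$.

**Lemma 4.2** (Conditional means). *There are $c,C>0$ such that*

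$$
|\mathbb E[Y_n^{\rm in}\mid\mathcal F_n]|\le C\,\frac{1+\|Z_n\|^2}{\Gamma},\qquad
\mathbb E[Y_n^{\rm out}\mid\mathcal F_n]\ge c\,\mathbf 1_{\mathcal K}(p(n))-C\,\frac{1+\|Z_n\|^2}{\Gamma}.
$$

*Proof.* We condition on $\mathcal F_n$ and move the origin to $z_n$. Write $p_0,v_0,\gamma_0,Z$ for the data at that time, $W$ for the fresh noise on $I(0)$, and $G=G[W]$. Let

$$
H=1+\|Z\|+\|G\|_{C^1(\mathcal C_T)}.
$$

The force on $[0,T]$ is $O(H)$. Hence there is a small $c_0>0$ such that $\mathcal G_n$ holds whenever $H\le c_0\gamma_0$.

*Step 1: The incoming observable.* The two pairings in $Y_n^{\rm in}$ are independent centered Gaussians, so the mean would vanish without the indicator. Since $\mathbf 1_{\mathcal G_n^c}\lesssim H^2/\gamma_0^2$, the indicator changes the mean by at most $Cw(-p_0)(1+\|Z\|^2)/\gamma_0^2$. This gives the first bound.

*Step 2: Expansion of the trajectory.* We may assume that $|p_0|\ge\Gamma/2$ and $|v_0-e_3|\le\delta$. Otherwise $Y_n^{\rm out}=0$ and $p_0\notin\mathcal K$.

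Let $r^0$ be the profile emitted by the straight path $tv_0$, and define

$$
\pi(t)=\int_0^t\Lambda(v_0)\big(Z+G+\mathsf F[r^0_\tau]\big)(\tau,\tau v_0)\,d\tau,\qquad y(t)=\frac{1-v_0\otimes v_0}{\gamma_0}\int_0^t\pi(\tau)\,d\tau.
$$

Both are affine functions of $W$.

Suppose that $H\le c_0\gamma_0$, and put $\Delta q(t)=q(t)-tv_0$. Since $|\nabla_p^jv|\lesssim\gamma^{-j}$, we have $\|\Delta q\|_{C^1}\lesssim H/\gamma_0$. In particular, $x:=q(T)\in\mathcal B$ if $c_0$ is small. The force differs from $\dot\pi$ by $O(H\|\Delta q\|_{C^1})$. Therefore

$$
p(t)=p_0+\pi(t)+O(H^2/\gamma_0),\qquad\Delta q(t)=y(t)+O(H^2/\gamma_0^2).\tag{4.3}
$$

*Step 3: Expansion of the outgoing field.* Let $\xi_f(x)=\langle W,f_x\rangle$ and $\Xi=1+\|\xi_f\|_{C^2(\mathcal B)}+\|\xi_g\|_{C^2(\mathcal B)}$. By (2.2),

$$
\langle\psi_T,f^{\rm out}\rangle=\xi_f(x)-\int_0^T\dot q\cdot\mathsf E[f_x](t,q(t))\,dt.
$$

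We expand the integral around the straight path, keeping $f_x$ fixed. On the straight path it vanishes, by (4.1) and $\int\kappa=0$.

In the first variation we integrate by parts, and (4.1) removes the boundary terms. Using $\nabla\times\mathsf E=-\partial_t\mathsf B$, the first variation equals

$$
\int_0^T\Delta q\cdot\big(-\partial_t\mathsf E+v_0\times(\nabla\times\mathsf E)\big)\,dt=-\int_0^T\Delta q\cdot\Lambda(v_0)(\partial_t\mathsf F[f_x])(t,tv_0)\,dt.
$$

From now on, $\xi_f$, $\xi_g$ and their gradients are evaluated at $Tv_0$. Together with (4.3), we obtain

$$
\langle\psi_T,f^{\rm out}\rangle=\xi_f+y(T)\cdot\nabla\xi_f+\int_0^Ty\cdot\tilde F_f\,dt+O(\Xi H^2/\gamma_0^2).
$$

Multiplying the expansions of the three factors of $Y_n^{\rm out}$ gives

$$
\begin{aligned}
Y_n^{\rm out}={}&\big(w(p_0)+\nabla w(p_0)\cdot\pi(T)\big)\xi_f\xi_g+w(p_0)\,y(T)\cdot\nabla(\xi_f\xi_g)\\
&+w(p_0)\int_0^Ty\cdot\big(\xi_g\tilde F_f+\xi_f\tilde F_g\big)\,dt+O(\Xi^2H^2/\gamma_0).
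\end{aligned}\tag{4.4}
$$

This identity also holds when $H>c_0\gamma_0$. In that case $Y_n^{\rm out}$ and all the explicit terms are $O((\gamma_0+H)\Xi^2)$, which is absorbed by the error.

*Step 4: The mean.* The fields $\xi_f$ and $\xi_g$ are independent, since they involve disjoint directions. Thus $\xi_f\xi_g$ and its gradient lie in the second Wiener chaos. They are orthogonal to the affine functions $\pi$ and $y$, so the first line of (4.4) has mean zero.

For the second line, we use $\mathbb E[\xi_gG]=\beta^{-1}\mathsf F[g_{Tv_0}]$ and the same identity for $f$. This yields

$$
\mathbb E[Y_n^{\rm out}\mid\mathcal F_n]=\frac{w(p_0)}{\beta\gamma_0}\,\Theta(v_0)+O\Big(\frac{1+\|Z\|^2}{\Gamma}\Big).
$$

The main term is non-negative, and it is bounded below when $p_0\in\mathcal K$. ∎

*Proof of Proposition 2.5.* By (2.5), each sum in (4.2) differs from the sum of its conditional means by at most $N/\Gamma$ w.o.p.

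Lemma 4.2 and Proposition 2.4 then give $\sum_{n<N}Y_n^{\rm in}\le CN/\Gamma$ w.o.p. By (4.2), the same bound holds for $\sum_{n<N}Y_n^{\rm out}$. Using Lemma 4.2 and Proposition 2.4 once more, we get w.o.p.

$$
c\,\#\{n<N:p(n)\in\mathcal K\}\le\sum_{n<N}Y_n^{\rm out}+CN/\Gamma\le C'N/\Gamma.
$$

The opening angle of $\mathcal K$ does not depend on $\Gamma$, so it remains to take $\Gamma$ large. ∎

## 5. Local coupling

In this section, we prove Proposition 2.6. Fix $\mathbf x=(p,Z)$ with $Z$ bounded. Let $\mathfrak h_+$ be the space of profiles in $\mathfrak h$ that vanish outside $I(0)$.

For a *control* $h\in\mathfrak h_+$, we solve (2.3) with $F=Z$ and $k=h$. We call $(T,h)$ *admissible* if $T\in\mathbb N$ and $T-|q(T)|>2R+1$. In this case, the initial memory field no longer acts on the charge after time $T$.

**Lemma 5.1** (Erasing the memory). *An admissible pair exists.*

*Proof.* We drive the charge first along $e_3$ and then along $-e_3$. By Lemma 3.1, the force due to $Z+\mathsf F[r_t]$ is bounded by some $B_0$ that does not depend on $h$. Let $M=100(B_0+1)$.

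Since $\kappa$ has a non-zero moment, we can write $\kappa=\kappa_0^{(l)}$, where $\kappa_0$ is supported in $[-R,R]$ and $\int\kappa_0\ne0$. Define $c$ by $c\int\kappa_0=3M/(8\pi)$. For large $S$, let $\varphi$ vanish on $s\le R$ and satisfy $\varphi^{(l)}=c\mathbf 1_{(R,S)}-c\mathbf 1_{(S,\infty)}$.

Take $h=\varphi(s)\Pi_\omega e_3$. Once $T$ is chosen, we truncate $h$ at $s=2T+R$, which does not affect the field on $\mathcal C_T$.

The function $\kappa*\varphi$ is bounded by $CM$. It equals $3M/(8\pi)$ on $[2R,S-R]$ and $-3M/(8\pi)$ on $[S+R,\infty)$. By (2.1), for $z\in\mathcal C$,

$$
\mathsf F[h](z)=(Me_3,0)+O\Big(\frac M{1+t}\Big)\quad\text{if }2t\le S-R,\qquad\mathsf F[h](z)=-(Me_3,0)+O\Big(\frac{MS}{1+t}\Big)\quad\text{for all }t.
$$

Hence $|p(t)-Mte_3|\le Mt/10$ on $[t_1,(S-R)/2]$, where $t_1$ does not depend on $S$. Choose $S$ so that this interval is longer than $4R+2$. Similarly, $|p(t)+Mte_3|\le Mt/10$ for all large $t$.

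On the first interval, $1-\omega\cdot v\ge1/2$ whenever $\omega_3\le0$. At large times, the same holds whenever $\omega_3\ge0$. Thus $u_\omega(z_T)>2R+1$ for all $\omega$ if $T$ is large. ∎

For an admissible pair, let
$$\mathcal D=\mathcal D(T,h)=\{s>u_\omega(z_T)-R-1\}\subset I(0).$$
Keeping this set fixed, we define the endpoint map of (2.3) by

$$
\Psi(p,F,k)=(q(T),p(T),\mathbf 1_{\mathcal D}b_T),\qquad k\in\mathfrak h_+.
$$

We will use Titchmarsh's theorem [T26]. It states that if two non-zero locally integrable functions on $\mathbb R$ have supports bounded below, then the infimum of the support of their convolution is the sum of the two infima. The mirrored statement holds for supports bounded above.

**Lemma 5.2** (Surjectivity). *There is an admissible pair $(T,h)$ for which $\partial_k\Psi(p,Z,h):\mathfrak h_+\to\mathbb R^6\times\mathbf 1_{\mathcal D}\mathfrak h$ is onto.*

*Proof.* For $c=(c_1,c_2)\in\mathbb R^6$, let $V_\omega(c)=\Pi_\omega c_1+c_2\times\omega$. Then $c\cdot(e,\omega\times e)=e\cdot V_\omega(c)$ for $e\perp\omega$. Comparing $\omega$ with $-\omega$ shows that

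$$
V_\omega(c)=0\ \text{ on a great circle}\quad\Longrightarrow\quad c=0.\tag{5.1}
$$

*Step 1: The cokernel.* Write the linearization of (2.3) as $\dot Y=\mathcal L(t)Y$ on $\mathbb R^6\times\mathfrak h$. The operators $\mathcal L(t)$ are bounded, so this equation can be solved in both time directions.

Let $\ell=(\alpha,m,\lambda)$ solve the adjoint equation $\dot\ell=-\mathcal L^*\ell$, and put $d=(m,m\times v)$. Then

$$
\partial_t\lambda_t(\omega,s)=-\kappa(u_\omega(z_t)-s)V_\omega(d(t)),\qquad\dot m=-\frac{1-v\otimes v}\gamma\,\alpha+(\text{terms linear in }m,\lambda).\tag{5.2}
$$

Since $\langle\ell_t,Y_t\rangle$ is conserved, the orthogonal complement of the range of $\partial_k\Psi$ is isomorphic to

$$
\mathcal N(T,h)=\{\ell_0:\ \lambda_0=0\text{ on }I(0),\ \ \lambda_T=0\text{ outside }\mathcal D(T,h)\}.
$$

The operator $\partial_k\Psi$ differs from the surjection $k\mapsto(0,0,\mathbf 1_{\mathcal D}k)$ by an operator that factors through $k\mapsto\mathsf F[k](z_\cdot)\in C([0,T])$. The latter is compact. Hence the range of $\partial_k\Psi$ is closed and $\mathcal N(T,h)$ is finite-dimensional.

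Choose an admissible pair for which $\dim\mathcal N(T,h)$ is minimal, and let $\ell_0\in\mathcal N(T,h)$. We will show that $\ell_0=0$.

*Step 2: Persistence under later controls.* Let $k\in\mathfrak h$ be supported in $I(z_T)$, and let $T'\ge T$ be an integer. Adding $k$ to $h$ changes neither the trajectory nor $\mathcal L$ on $[0,T]$. By (5.2), $\lambda$ does not change outside $\mathcal D(T,h)$ after time $T$. Thus $\mathcal N(T',h+k)\subset\mathcal N(T,h)$, and minimality forces equality.

Consequently, the adjoint solution $\ell^k$ with data $\ell_0$ and control $h+k$ satisfies

$$
\lambda^k_{T'}=0\quad\text{outside }\mathcal D(T',h+k).\tag{5.3}
$$

For $t\ge T$ we have $Z(z_t)=0$, so $\gamma+\frac12\|b_t\|^2$ is conserved. The speed then stays away from $1$, and $u_\omega(z_t)\to\infty$ uniformly in $\omega$.

*Step 3: A test solution.* Fix $t_0>T$. Let $\tilde\ell$ be the adjoint solution, for the control $h$, with $\tilde\ell_{t_0}=(e_1,0,0)$. On bounded sets of $s$ and for large $t$, its last component equals

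$$
-\int_{t_0}^\infty\kappa(u_\omega(z_\tau)-s)V_\omega(\tilde d(\tau))\,d\tau.
$$

If this vanished identically, Titchmarsh's theorem and (5.1) would give $\tilde m=0$ on $[t_0,\infty)$. That contradicts the second equation in (5.2) at $t_0$.

Hence there are $f\in\mathfrak h$ and an integer $T'>t_0$ such that
$$\operatorname{supp}f\subset\{s<u_\omega(z_{T'})-R-2\},\qquad\langle\tilde\lambda_{T'},f\rangle\ne0.$$
Let $Y=(y,\pi,\cdot)$ solve the linearized equation with $Y_{T'}=(0,0,f)$. Since $\langle\tilde\ell,Y\rangle$ is conserved, $y(t_0)\ne0$.

*Step 4: The second variation.* By (5.3), $\langle\lambda^k_{T'},f\rangle=0$ for all small $k$ supported in $I(z_T)$. Differentiating in $k$ gives

$$
\int_T^{T'}\big\langle\ell_t,\,D^2\mathcal V[(\delta q,\delta p,k+\delta r),Y]\big\rangle\,dt=0.
$$

Here $\mathcal V$ is the vector field of (2.3). The triple $(\delta q,\delta p,\delta r)$ solves the linearized equation with zero data at time $T$ and source $(0,\Lambda(v)\mathsf F[k](z_t),0)$.

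By Duhamel's formula, the contribution of this triple is an integral of $\mathsf F[k](z_t)$ against a continuous function. The direction $(0,0,k)$ contributes one more such term, from the variation of $v\times\mathsf B[k]$ in $v$, and one term containing the gradient of $\mathsf F[k]$. Thus, for some continuous $c:[T,T']\to\mathbb R^6$ independent of $k$,

$$
\int_T^{T'}\Big(c(t)\cdot\mathsf F[k](z_t)+d(t)\cdot(y(t)\cdot\nabla_x)\mathsf F[k](z_t)\Big)dt=0.
$$

Put $\bar c(t)=\int_t^{T'}c$ and integrate the first term by parts. Since $k$ is arbitrary, we find for all $(\omega,s)\in I(z_T)$ that

$$
\int_T^{T'}\kappa'(u_\omega(z_t)-s)\Big[(1-\omega\cdot v)V_\omega(\bar c)-(\omega\cdot y)V_\omega(d)\Big]dt=0.
$$

By Titchmarsh's theorem, the bracket vanishes on $[T,T']$ for every $\omega$.

At $t=t_0$, we first take $\omega\perp y(t_0)$, and (5.1) gives $\bar c(t_0)=0$. Then $V_\omega(d(t_0))=0$ off this great circle, and hence everywhere. By (5.1), $m(t_0)=0$.

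Since $t_0>T$ was arbitrary, (5.2) shows that $\lambda_t$ is constant for $t\ge T$. Letting $T'\to\infty$ in (5.3) shows that it is zero, and then (5.2) gives $\alpha=0$. Therefore $\ell=0$. ∎

We also need the following elementary form of Ramer's change of variables [R74]. Let $\mathbb B=H^8(\mathcal C_T;\mathbb R^6)$.

**Lemma 5.3** (Small shifts). *If $k:\mathbb B\to\mathfrak h_+$ is $C^1$ and $\|k\|+\|Dk\|\le\eta$ everywhere, then the laws of $W+k(G[W])$ and $W$ are at total variation distance $O_T(\eta)$.*

*Proof.* We may assume that $\eta$ is small. Let $P_j$ be finite-rank orthogonal projections increasing to the projection onto $\mathfrak h_+$, and let $k_j=P_jk(\mathsf F[P_jW])$. The operator $\mathsf F:\mathfrak h_+\to\mathbb B$ is Hilbert–Schmidt, so $\|Dk_j\|_{HS}\lesssim\eta$.

By the finite-dimensional change of variables formula and Gaussian integration by parts, the relative entropy of $W+k_j$ with respect to $W$ is

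$$
\mathbb E\Big[\tfrac\beta2\|k_j\|^2+\operatorname{tr}Dk_j-\log\det(1+Dk_j)\Big]\lesssim\eta^2.
$$

We apply Pinsker's inequality and let $j\to\infty$. Since $k_j\to k(G[W])$ in probability, lower semicontinuity of $d_{TV}$ gives the claim. ∎

*Proof of Proposition 2.6.* Take $(T,h)$ from Lemma 5.2, and put $G_*=\mathsf F[h]\in\mathbb B$. Since $\mathbb B\subset C^5$, the map $\Psi$ is $C^2$ on $\mathbb R^3\times\mathbb B\times\mathfrak h_+$. Its $k$-derivative at $(p,Z+G_*,0)$ equals that at $(p,Z,h)$, and is therefore onto.

We apply the implicit function theorem on the orthogonal complement of the kernel. For $\mathbf x'=(p',Z')$ near $\mathbf x$ and $G$ near $G_*$, it gives a $C^2$ solution $k=k(\mathbf x',G)$ of

$$
\Psi(p',Z'+G,k)=\Psi(p,Z+G,0),\qquad k(\mathbf x,G)=0.\tag{5.4}
$$

On a small neighborhood, $\|k\|+\|D_Gk\|\lesssim|p'-p|+\|Z'-Z\|_{\mathbb B}$.

We multiply $k$ by a smooth cutoff in $G$ that equals one on a smaller ball $U$ around $G_*$. We choose $U$ so small that, for $G\in U$, the solution from $\mathbf x$ satisfies $T-|q(T)|>2R$ and $\mathcal D^c\subset O(z_T)$.

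On the event $\{G[W]\in U\}$, compare the solution from $\mathbf x$ driven by $W$ with the solution from $\mathbf x'$ driven by $W+k(\mathbf x',G[W])$. By (5.4), they have the same $q(T)$ and $p(T)$, and their profiles differ only in $O(z_T)$. Moreover, $Z$ and $Z'$ vanish on $z_T+\mathcal C$. By (2.4), the two solutions have the same $X_T$.

Let $\nu$ be the law of $(q(T),X_T)$ from $\mathbf x$, restricted to $\{G[W]\in U\}$. It is non-zero, because $G_*$ lies in the Cameron–Martin space of $G[W]$. We have shown that $\nu$ is dominated by the law of the outcome from $\mathbf x'$ under the shifted noise. By Lemma 5.3, the distance of that law from $Q^T(\mathbf x',\cdot)$ tends to zero as $\mathbf x'\to\mathbf x$. ∎

## Appendix A. Invariance and reversibility

*Proof of Lemma 2.1.* We allow arbitrary initial positions and consider the $\sigma$-finite measure
$$\mathfrak m=dq\otimes e^{-\beta\gamma}dp\otimes\operatorname{Law}(W).$$
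Let $P_j$ be the projection onto the first $j$ elements of an orthonormal basis of $\mathfrak h$ consisting of smooth compactly supported functions.

In (2.2), replace $\mathsf F[a]$ by $\mathsf F[P_ja]$ and apply $P_j$ to the right side of the last equation. The resulting vector field in $(q,p,P_ja)$ is divergence-free, because $v=\nabla_p\gamma$. It conserves $\gamma+\frac12\|P_ja\|^2$ and leaves the other coordinates of $a$ fixed. Hence its flow preserves $\mathfrak m$.

Along a subsequence, $\mathsf F[P_jW]\to\mathsf F[W]$ a.s. in $C^1_{\rm loc}$. Also $P_j\to1$ uniformly on compact subsets of $\mathfrak h$. By Gronwall's inequality, the truncated $(q,p,r)$ converge to the solution of (2.2).

We test against bounded continuous cylinder functions with compact support in $q$. Since $|\dot q|\le1$, dominated convergence shows that (2.2) preserves $\mathfrak m$.

The law of $W$ is invariant under each $\theta_z$. Therefore, for $\zeta\in C_c(\mathbb R^3)$ and bounded measurable $\varphi$, the integral
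$$\int\zeta(q(t))\,\varphi(p(t),\psi_t)\,d\mathfrak m$$
does not depend on $t$. By translation covariance, we can integrate out the initial position. The integral is then a constant times $\mathbb E\varphi(p(t),\psi_t)\int\zeta$. Since $(p,\psi)$ evolves by an autonomous flow, the process is stationary.

Finally, $\kappa$ is odd, so $\mathsf F[a^\sharp](t,x)=(\mathsf E[a],-\mathsf B[a])(-t,x)$. It follows that $(q(-t),-p(-t),a_{-t}^\sharp)$ solves (2.2) whenever $(q,p,a)$ does. Thus $(p,\psi)\mapsto(-p,\psi^\sharp)$ reverses the flow. This map also preserves the equilibrium law, which proves reversibility. ∎

## Appendix B. Regularity and the Markov property

We first check that $W$ is a.s. regular. Consider the difference of two consecutive approximations of $\partial_{z'}^\alpha\mathsf F^z[W](z')$. It is a Gaussian field in $(z,z')$ with variance $O(2^{-j})$. Its increments over a distance $d\le1$ have variance $O(d)$, uniformly in $j$, and hence $O(2^{-j/2}d^{1/2})$. By Kolmogorov's criterion, the suprema of these fields on compact sets are a.s. summable in $j$.

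*Proof of Lemma 2.3.* The field on $\{z':z'\le z\}$ is $\mathcal F_z$-measurable, and a trajectory never returns to this set after leaving it. Hence $\{z_n\prec z\}\in\mathcal F_z$. On this event, the trajectory up to time $n$ is determined by $\mathcal F_z$. So are the other quantities in part 1, since they involve $W$ only outside $I(z)$.

For part 2, let $z^j=(n+2^{1-j},x^j)$, where $x^j$ is a point of $2^{-j}\mathbb Z^3$ nearest to $q(n)$. Then $z_n\prec z^j$ and $z^j\to z_n$.

If $\mathcal E\in\mathcal F_n$, then $\mathcal E\cap\{z^j=z\}\in\mathcal F_z$ for each of the countably many values $z$ of $z^j$. For deterministic $z$, the pair $((\theta_zW)|_{I(0)},J[\theta_zW])$ is independent of $\mathcal F_z$, and its law does not depend on $z$. Summing over $z$ proves the claim with $z^j$ in place of $z_n$. The pair depends continuously on $z$, so we can let $j\to\infty$. ∎
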